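# Beyond the Weyl exponent for cusp forms on Fuchsian groups: Fourier coefficients and the sixth moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normalized Fourier coefficients of a cusp form on any cofinite Fuchsian group are $O(|n|^{1/3-\delta})$, with an absolute $\delta>0$. This breaks the exponent $1/3$ of Good and of Bernstein–Reznikov. We also prove $\int_0^T|L(\frac12+it,f)|^6dt\ll T^{2-\delta}$. This is a power saving over Jutila's bound, already for the modular group, and it improves every moment of order $2<p\le6$.

## 1. Introduction

Let $\Gamma$ be a lattice in $G=\mathrm{PSL}_2(\mathbb R)$ in which the stabilizer of $\infty$ is generated by $z\mapsto z+1$. It need not be arithmetic. A *cusp form* means one of the following:

- a holomorphic cusp form of real weight $k>0$ and unitary multiplier system, with expansion $f(z)=\sum_{n\ge1}\lambda(n)n^{(k-1)/2}e(nz)$;
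- a Maass cusp form of weight zero, $f(z)=\sqrt y\sum_{n\ne0}\lambda(n)K_\nu(2\pi|n|y)e(nx)$, with $0\le\Re\nu<\frac12$.

**Fourier coefficients.** Hecke's bound is $\lambda(n)\ll|n|^{1/2}$. For general $\Gamma$, Good [Go] reached the exponent $1/3$ for holomorphic forms in 1981. After work of Sarnak [Sa] and Petridis [Pe], Bernstein and Reznikov [BR] proved $\lambda(n)\ll|n|^{1/3+\varepsilon}$ for Maass forms. Sarnak has suggested that the Ramanujan bound may hold in this generality (see [BR, §0.7]).

Better exponents are known for subgroups of the modular group (see [Se]). For non-arithmetic groups, such as most Hecke triangle groups, $1/3$ has to my knowledge remained the record.

**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for every $\Gamma$ and every cusp form $f$,*
$$\lambda(n)\ll_f|n|^{1/3-\delta}.$$

**Moments.** Suppose also that, for some $q>0$ and $Sz=-1/(qz)$, the form $f|S$ is a cusp form in the above sense for $S^{-1}\Gamma S$. This says that $0$ is a cusp at which the multiplier is trivial. Then $L(s,f)=\sum_{n\ge1}\lambda(n)n^{-s}$ continues analytically.

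Jutila [Ju, Theorem 4.7] proved in 1987 that the sixth moment is $O(T^{2+\varepsilon})$ for holomorphic forms of level one. Interpolation then gives $O(T^{3/2+\varepsilon})$ for the fourth moment. Pearce-Crump [PC] recently extended both bounds to holomorphic newforms of any level. The pointwise sub-Weyl bound of [HMSS] does not improve these moments, because values of size $T^{1/4}$ are already critical.

**Theorem 2.** *There is an absolute constant $\delta>0$ such that, for every such $f$ and all $T\ge1$,*
$$\int_0^T|L(\tfrac12+it,f)|^6\,dt\ll_fT^{2-\delta}.$$
*For $2\le p\le6$, the $p$-th moment is $O_{f,\varepsilon}(T^{(p+2)/4-\delta(p-2)/4+\varepsilon})$. In particular, the fourth moment is $O(T^{3/2-\delta/2+\varepsilon})$.*

The constant $\delta$ is effective but very small, and I have not computed it. The Riemann hypothesis for $L(s,f)$ would give more than Theorem 2. A proof has been announced for Dirichlet $L$-functions (see [Ba]), but I know of none for a cusp form of level one. Theorem 2 does not require an Euler product.

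**Method.** The starting point is the key idea of Miao and Zhang [MZ] and of de Faveri and Pandey [FP], which builds on Guth and Maynard [GM]. After duality, the correlations of perturbed square-root phases are not bounded one at a time. One keeps their stationary phases, applies Hölder's inequality, and estimates a higher additive energy of the parameter set.

In those papers the energy bound comes from pointwise bounds on the coefficients, which we lack. We show instead that equidistribution of the parameters at a very coarse scale controls an energy of Vinogradov type. A version of Vinogradov's method then gives cancellation in bilinear sums over very sparse sets (§§2–3). To reach such sums we use an analogue, for general $\Gamma$, of Jutila's Farey dissection (§4). That step also draws on [BR] and on Venkatesh's use of equidistribution [Ve].

**Conventions.** We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $f$, $\Gamma$, $\varepsilon$, fixed smooth functions and fixed parameters. The exponents called $c,C,\eta,\delta$ never depend on $f$ or $\Gamma$. The parameters $N$ and $T$ are large. Squares and cubes are half-open and parallel to the axes, and $|\cdot|$ on $\mathbb R^d$ is the sup norm.

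## 2. A bilinear estimate for sparse sets

Let $M$ be a large power of $2$. A probability measure $\nu$ on $[0,1)^2$ is *$M$-uniform* if every dyadic square of side $1/M$ has mass $M^{-2}$. Nothing is assumed at finer scales.

Given $D$, let $\gamma(x)=(x^a)_{1\le|a|\le D}\in\mathbb R^d$ list the nonconstant monomials of total degree $|a|\le D$. Put
$$\widehat\nu(\xi)=\int e(\xi\cdot\gamma(x))\,d\nu(x).$$

**Lemma 3 (higher energy).** *For integers $A\ge1$ and $D\ge2A$ there is an integer $h\geq1$ such that every $M$-uniform $\nu$ satisfies*
$$\int_{|\xi|\le M^A}|\widehat\nu(\xi)|^{2h}\,d\xi\ll_{A,D}M^{3A^3}.$$

What matters is that the exponent does not depend on $D$.

*Proof.* For $0\le s\le4D$, let $\ell_s$ be the largest integral power of $2$ not exceeding $M^{-s/(8D)}$. Let $\nu_{s,z}$ be the normalized restriction of $\nu$ to the dyadic square of side $\ell_s$ containing $z$. Put $h_0=4d^2DA$ and $h=(4D+1)h_0$.

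For fixed $\xi$, the functions $z\mapsto\widehat\nu_{s,z}(\xi)$ form a martingale with respect to $\nu$. Applying the conditional Jensen inequality successively, from the finest scale upwards, gives
$$|\widehat\nu(\xi)|^{2h}\le\int F_z(\xi)\,d\nu(z),\qquad F_z=\prod_{s=0}^{4D}|\widehat\nu_{s,z}|^{2h_0}.$$
It suffices to bound the integral of $F_z$ for each fixed $z$.

Write $\xi\cdot\gamma(x)=\text{const}+\sum_a\zeta_a(x-z)^a$. The map $\xi\mapsto\zeta$ is unipotent with bounded entries. Split $\zeta=(\zeta',\zeta'')$, where $\zeta'$ consists of the $A(2A+1)-1$ coordinates with $|a|<2A$.

The function $F_z$ is nonnegative and is the Fourier transform of a probability measure. Triangle functions have nonnegative Fourier transform. Hence the integral of $F_z$ against a product of triangle functions in $\zeta''$ is largest at $\zeta'=0$, and
$$\int_{|\xi|\le M^A}F_z\,d\xi\ll M^{2A^3+A^2-A}\int_{|\zeta''|\ll M^A}F_z(0,\zeta'')\,d\zeta''.\tag{1}$$

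The range $|\zeta''|\le M^{1/(8d)}$ contributes $O(M^{1/8})$ to the last integral. In the remaining range put $o_s=\max_{|a|\ge2A}|\zeta_a|\ell_s^{|a|}$. Then
$$o_0>M^{1/(8d)},\qquad o_{4D}\ll1,\qquad o_s\ll M^{1/8}o_{s+1}.$$
So some $s$ has $M^{1/(8d)}\le o_s\ll M^{1/4}$.

On the corresponding square the phase has gradient $O(o_s/\ell_s)=O(M^{3/4})$. Replacing $\nu_{s,z}$ by normalized Lebesgue measure therefore costs $O(M^{-1/4})$. Van der Corput's estimate for polynomial phases [SW, Proposition 2.1] says that $\int_{[0,1]^2}e(P)\ll_D\|P\|^{-1/D}$, where $\|P\|$ is the largest modulus of a nonconstant coefficient. Thus
$$\widehat\nu_{s,z}\ll M^{-1/4}+o_s^{-1/D}\ll M^{-1/(8dD)},$$
and $F_z\ll M^{-dA}$. The last integral in (1) is therefore $O(M^{1/8})$, which proves the lemma. ∎

For a function $\Phi$ on a product $B_1\times B_2$ of squares, let $\partial_i$ differentiate in the first coordinate of $B_i$. Put
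$$\mathcal D_J\Phi=\det(\partial_1^i\partial_2^j\Phi)_{1\le i,j\le J}.$$

**Proposition 4.** *For $0<\eta<1$ there are an odd integer $J$ and constants $0<\beta\le\eta/2$ and $c>0$ with the following property. Let $B_1,B_2$ be squares of side $\varrho=N^{-\beta}$. Assume that:*

- *$\Phi$ is real on $B_1\times B_2$, and is holomorphic with $|\Phi|\le N$ on its complex $\varrho^{1/2}$-neighbourhood;*
- *$|\mathcal D_J\Phi|\ge1/N$ on $B_1\times B_2$;*
- *$\mu_i$ is a complex measure on $B_i$ with $|\mu_i|(B)\le N^{-2\eta}$ for every square $B$ of side $N^{-\eta}$.*

*Then $\iint e(N\Phi)\,d\mu_1d\mu_2\ll_\eta\varrho^4N^{-c}$.*

*Proof.* Choose
$$A=\lceil4/\eta\rceil+2,\quad J=12A^3+7,\quad\beta=\min\Big(\frac\eta2,\frac1{2J+2}\Big),\quad D=\lceil6/\beta\rceil.$$
Let $M$ be the largest power of $2$ not exceeding $N^{\eta/2}$. Then $N^2=o(M^A)$ and $\varrho/M\ge N^{-\eta}$.

Rescale each $B_i$ to $[0,1)^2$. Each dyadic square of side $1/M$ now has $|\mu_i|$-mass at most $4\varrho^2M^{-2}$. By adding mass where necessary, write $\mu_i=4\varrho^2\alpha_i\nu_i$ with $\nu_i$ being $M$-uniform and $|\alpha_i|\le1$.

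By Cauchy's estimates, the rescaled $N\Phi$ has Taylor coefficients at most $N^2$. Its Taylor polynomial of degree $D$ approximates it within $O(N^2\varrho^{D/2})=O(1/N)$. Absorb into the $\alpha_i$ the terms involving only one of the two squares. It remains to save a power of $M$ in
$$\Sigma=\iint\alpha_1(x)\alpha_2(y)\,e\big(\gamma(x)\cdot\mathbf C\gamma(y)\big)\,d\nu_1(x)\,d\nu_2(y).$$
Here $\mathbf C$ is a real matrix with entries at most $N^2$. It has a $J\times J$ minor of modulus
$$\mathfrak m\gg N^{J-1}\varrho^{J(J+1)}\ge N^{J/2-1}\ge M^{6A^3+2}.$$

Take $h$ from Lemma 3. Let $y_1,\dots,y_{2h}$ be independent with law $\nu_2$, and put $Y=\sum_{i\le h}\gamma(y_i)-\sum_{i>h}\gamma(y_i)$. Hölder's inequality in $x$ gives
$$|\Sigma|^{2h}\le\mathbb E\,|\widehat\nu_1(\mathbf CY)|,\qquad\text{where }|\mathbf CY|\le M^A/2.$$

Put $c_1=1/(2h+d)$ and $\Lambda=\{|\xi|\le M^A/2:|\widehat\nu_1(\xi)|\ge M^{-c_1}\}$. Since $\widehat\nu_1$ is $O(1)$-Lipschitz, a cube of side $\asymp M^{-c_1}$ about any point of $\Lambda$ contributes $\gg M^{-1}$ to the integral in Lemma 3. So $\Lambda$ is covered by $O(M^{3A^3+1})$ unit cubes.

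The characteristic function of $Y$ is $|\widehat\nu_2|^{2h}$. Majorizing a cube $B$ of side $M^{-A}$ by a product of Fejér kernels and applying Lemma 3 gives $\mathbb P(Y\in B)\ll M^{3A^3}\operatorname{vol}B$. The image $\mathbf CB$ has diameter $o(1)$. Hence, for any unit cube $B'$ with concentric double $2B'$,
$$\mathbb P(\mathbf CY\in B')\ll M^{3A^3}\operatorname{vol}\{|y|\le h+1:\mathbf Cy\in2B'\}\ll M^{3A^3}/\mathfrak m.$$
The last step integrates first over the $J$ variables of the minor. Altogether,
$$|\Sigma|^{2h}\ll M^{-c_1}+M^{6A^3+1}/\mathfrak m\ll M^{-c_1}.\qquad∎$$

## 3. Correlations of waves

For $p=(\theta,\sigma,\omega)$ with $|\theta|\le\frac1{100}$, $\frac1{20}\le\sigma\le2$ and $\omega\ge0$, put
$$q_p(v)=(1+\theta v)(1+(\theta+\omega)v),\qquad\psi_p(v)=\sigma\int_0^v\frac{dx}{q_p(x)}.$$
A *wave* with parameter $p$ is a function $u(v)=A(v)e(N\psi_p(v))$, where $A$ is smooth, supported in $[\frac12,3]$, and $A^{(i)}\ll_i1$. These are the Fourier duals of square-root phases, and $\omega$ plays the role of the perturbation in [FP, MZ].

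For two waves put $\Delta=|\theta_1-\theta_2|$. We call them *transversal* if $\Delta>0$ and $\omega_1,\omega_2\le\Delta/\log N$.

**Lemma 5.** *For transversal waves, $\langle u_1,u_2\rangle\ll(N\Delta)^{-1/2}$. More precisely, $\psi=\psi_{p_1}-\psi_{p_2}$ has at most one critical point $v_*\in[\frac14,4]$. With $\Phi=\psi(v_*)$,*
$$\langle u_1,u_2\rangle=\frac{e(\pm\frac18)A_1(v_*)\overline{A_2(v_*)}}{|N\psi''(v_*)|^{1/2}}\,e(N\Phi)+O\big((N\Delta)^{-3/2}\big).\tag{2}$$
*The sign is that of $\theta_2-\theta_1$, and the main term is omitted if there is no critical point.*

*If $v_*\in[\frac12,3]$, then $v_*$, $\Phi$ and $\psi''(v_*)$ extend holomorphically to a polydisc of radius $\gg\Delta$ about $(p_1,p_2)\in\mathbb C^6$. There $v_*$ moves by at most $\frac18$, $\Phi\ll1$, and $|\psi''(v_*)|\asymp\Delta$.*

*Proof.* Write $q_i=q_{p_i}$, $R=\log(q_1/q_2)$ and $\ell=\log(\sigma_1/\sigma_2)$. Then
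$$\psi'=\frac{\sigma_2}{q_2}\big(e^{\ell-R}-1\big).$$
Direct differentiation shows that on the complex disc $|v|\le5$,
$$\Big|\frac{R'(v)}{2(\theta_1-\theta_2)}-1\Big|\le\frac14.$$
So $R=\ell$ has at most one root in $[\frac14,4]$.

If it has one, then $\psi'/\Delta$ and its derivatives are bounded on $[0,\frac92]$, and $|\psi'(v)|\asymp\Delta|v-v_*|$ there. Stationary phase [Hö, Theorem 7.7.5] gives (2). If it has none, then $|\psi'|\asymp\Delta+|\ell|$ on $[\frac12,3]$ and the higher derivatives are $O(\Delta+|\ell|)$, so integration by parts gives (2). The first assertion follows, being trivial for $N\Delta\le1$.

A change of the parameters by at most $c_0\Delta$ changes $R-\ell$ by $O(c_0\Delta)$. For small $c_0$, Rouché's theorem on $|v-v_*|=\frac18$ gives the final assertions. ∎

**Proposition 6.** *For $0<\eta<1$ there are $c,C>0$ with the following property. Let $H\ge2$ and $\rho=N^{-\eta}$. Let $\mathcal U_1,\mathcal U_2$ be finite families of waves such that every pair in $\mathcal U_1\times\mathcal U_2$ is transversal with $\Delta\ge1/H$. Assume that one of the following holds for both $i=1$ and $i=2$.*

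*(i) On $\mathcal U_i$ we have $\omega=\epsilon_i\sigma$ with a constant $0\le\epsilon_i\le\rho$. Every square of side $\rho$ contains $(\theta,\sigma)$ for at most $Z\rho^2$ members of $\mathcal U_i$.*

*(ii) On $\mathcal U_i$ the parameters $\theta=\theta_i$ and $\omega=\omega_i\ge1/H$ are constant, and $\frac1{10}\le\omega_1/\omega_2\le10$. Every interval of length $\rho$ contains $\sigma$ for at most $Z\rho$ members of $\mathcal U_i$.*

*Then*
$$\sum_{u_1\in\mathcal U_1}\sum_{u_2\in\mathcal U_2}\langle u_1,u_2\rangle\ll H^CZ^2N^{-1/2-c}.$$

*Proof.* We have $|\mathcal U_i|\ll Z$. By Lemma 5 and by taking $C$ large, we may assume that $H$ is at most an arbitrarily small fixed power of $N$.

In case (i) use the coordinates $(\theta,\sigma)$. In case (ii) use $\sigma$ as first coordinate, and a dummy second coordinate carrying Lebesgue measure on $[0,1)$. Take $J$ and $\varrho$ from Proposition 4, and partition both parameter planes into squares of side $\varrho$.

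Consider a pair of squares containing a pair of waves for which the main term of (2) is nonzero. Lemma 5 supplies the holomorphy required in Proposition 4. It also shows that replacing $v_*$ in the amplitudes, and $\psi''(v_*)$, by constants costs $O(H^{3/2}\varrho N^{-1/2})$ per pair of waves. The amplitudes then separate, and Proposition 4 bounds the resulting sum by $O(Z^2H^{1/2}\varrho^4N^{-1/2-c})$. There are $O(\varrho^{-4})$ pairs of squares, so it remains only to check that $|\mathcal D_J\Phi|\ge1/N$.

*Case (i).* First set $\epsilon_1=\epsilon_2=0$, which keeps us inside the polydisc of Lemma 5. Then $\psi_p=\sigma v/(1+\theta v)$, and the critical point satisfies $\sqrt{\sigma_1}/(1+\theta_1v_*)=\sqrt{\sigma_2}/(1+\theta_2v_*)$. Since $v_*\asymp1$, this gives
$$|\sqrt{\sigma_1}-\sqrt{\sigma_2}|\asymp\Delta,\qquad\Phi=\frac{(\sqrt{\sigma_1}-\sqrt{\sigma_2})^2}{\theta_1-\theta_2}.$$
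Therefore
$$|\mathcal D_J\Phi|=|\sqrt{\sigma_1}-\sqrt{\sigma_2}|^{2J}\Delta^{-J(J+2)}\det\big((i+j)!\big)_{1\le i,j\le J}\gg1.$$
The last determinant is positive, being a Gram determinant for $e^{-x}dx$ on $(0,\infty)$. By Cauchy's estimates, restoring the $\epsilon_i$ changes $\mathcal D_J\Phi$ by $O(H^{O_J(1)}\rho)=o(1)$.

*Case (ii).* The critical point is a root of $P=\sigma_1q_2-\sigma_2q_1$. We have $\partial_1\Phi=\int_0^{v_*}dx/q_1$ and $\partial_2v_*=q_1(v_*)/P'(v_*)$. Hence
$$\partial_1\partial_2\Phi=1/P'(v_*)=\pm(\operatorname{disc}P)^{-1/2}.$$
Expanding gives $\operatorname{disc}P=\sigma_1^2\omega_2^2+\sigma_2^2\omega_1^2+\sigma_1\sigma_2K$, where
$$K=(2\theta_1-2\theta_2+\omega_1-\omega_2)^2-\omega_1^2-\omega_2^2\asymp\Delta^2.$$
Put $z=\sigma_1\omega_2/(\sigma_2\omega_1)\asymp1$ and $\xi=\omega_1\omega_2/K$, so that $H^{-2}\ll\xi\ll(\log N)^{-2}$. Then
$$\pm(\sigma_1\sigma_2K)^{1/2}\,\partial_1\partial_2\Phi=\big(1+\xi(z+z^{-1})\big)^{-1/2}=\sum_{n\in\mathbb Z}b_nz^n,$$
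where $b_n=\binom{-1/2}{|n|}\xi^{|n|}(1+O_n(\xi^2))$ and $b_n\ll(2\xi)^{|n|}$.

Removing the factors $\sigma_i^{-1/2}$ and passing to the variables $\log\sigma_i$ are triangular row and column operations with diagonal entries $\asymp1$. Since $K\ll1$, the Cauchy–Binet formula gives
$$|\mathcal D_J\Phi|\gg\Big|\det\Big(\sum_nb_nz^nn^{i+j}\Big)_{0\le i,j<J}\Big|=\Big|\sum_{n_1<\dots<n_J}\prod_ib_{n_i}z^{n_i}\prod_{i<j}(n_i-n_j)^2\Big|.$$
As $J$ is odd, $\sum|n_i|$ is minimized by a unique set, namely the consecutive integers centred at $0$. That term dominates as $\xi\to0$. Thus $|\mathcal D_J\Phi|\gg\xi^{(J^2-1)/4}\gg H^{-J^2}$, which suffices. ∎

## 4. Folding the automorphic distribution

### 4.1. The distribution

Put $\kappa=k$ in the holomorphic case and $\kappa=1-2\nu$ in the Maass case. From now on $k=\Re\kappa$. Define
$$\tau(x)=\sum_{n\ne0}\lambda(n)|n|^{(\kappa-1)/2}e(nx),\qquad(\tau|g)(v)=g'(v)^{\kappa/2}\tau(gv),$$
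the latter away from the pole of $g\in G$. The distribution $\tau$ is periodic with mean zero. We use two standard facts.

**(D1)** For $\gamma\in\Gamma$, on any interval avoiding the pole, $\tau|\gamma$ is a constant multiple of $\tau$, and the constant has modulus one.

**(D2)** For some $A_0$, we have $\int(\tau|g)\phi\ll\|\phi\|_{C^{A_0}}$, uniformly in $g\in G$ and in $\phi\in C_c^\infty(-1,1)$ supported away from the pole.

In the holomorphic case, $\tau|g$ is the boundary value of $f|_kg$ up to a locally constant phase. Also $(f|_kg)(z)\ll(\Im z)^{-k/2}$ uniformly in $g$. Both facts follow; see [Hö, §3.1] for boundary values.

In the Maass case, $\tau$ is a multiple of the automorphic distribution of $f$ in the line model [MS], which gives (D1). The function $g\mapsto\int(\tau|g)\phi$ is the cusp form attached to the smooth vector $\phi$. Its supremum is bounded by the third Sobolev norm of that vector [BR, §4.1], which gives (D2).

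These properties are preserved by $\tau(x)\mapsto\tau(-x)$, with $\Gamma$ reflected, and by complex conjugation, with $\kappa$ conjugated.

### 4.2. Spacing of the arcs

Let $n(x)$, $a(y)$, $\bar n(\theta)$ be the maps $v\mapsto v+x$, $v\mapsto yv$, $v\mapsto v/(1+\theta v)$. Call $\varphi:\mathbb R\to(0,\infty)$ *tame* if $\varphi\asymp1$ and $\varphi$ is $O(1)$-Lipschitz.

**Lemma 7.** *Let $Q\ge2$ be an integer. There are elements*
$$g_j=n(x_j)a(r_j/Q)\bar n(\theta_j)\quad(0\le j<Q),\qquad|Qx_j-j|,\ |r_j-1|,\ |\theta_j|\le\tfrac1{100},$$
*lying in $O(\log Q)$ cosets $\Gamma g$. Call the set $\mathcal J$ of indices belonging to one coset a class. For every class:*

*(a) the $\theta_j$ with $j\in\mathcal J$ are $1/(2Q)$-separated;*

*(b) for tame $\varphi$, real $\theta$ and $\rho\ge Q^{-1/30}$,*
$$\#\{j\in\mathcal J:|\theta_j-\theta|\le\rho,\ |r_j-\varphi(x_j)|\le\rho\}\ll\rho^2Q.$$

*Proof.* The points $\Gamma n(j/Q)a(1/Q)$ lie within distance $O(\log Q)$ of a fixed point of $\Gamma\backslash G$. So they have height $Q^{O(1)}$ in every cusp. The sets $a(2^{-i})n([0,1])a([2^i,2^{i+1}])$, for $i\ge0$, lie in one compact set. By reduction theory, our points are therefore covered by $O(\log Q)$ sets $\Gamma gU$, where $U$ is any fixed neighbourhood of the identity. Taking $U$ small gives the $g_j$.

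Suppose $h=n(x)a(y)\bar n(\theta)$ and $h'=n(x')a(y')\bar n(\theta')$ lie in the same coset. The lower left entry of $h'h^{-1}\in\Gamma$ is $\pm(\theta'-\theta)/\sqrt{yy'}$. By Shimizu's lemma it is zero or has modulus at least one. So
$$|\theta-\theta'|\ge\sqrt{yy'},\qquad\text{or else}\qquad\theta=\theta',\ y=y',\ x-x'\in\mathbb Z.\tag{3}$$
This proves (a).

For (b), multiply on the right by $\bar n(-\theta)$ to reduce to $\theta=0$, and call the coset $\Gamma g$. We may assume that $\rho$ is small. Let $U_\rho$ be the $\rho$-ball about the identity in a left-invariant metric. Put $\mathcal C=\{n(x)a(\varphi(x)):|x|\le2\}$, and let $K_0$ be a large constant.

By right convolution, choose smooth functions $\phi$ on $G$ and $\psi$ on $\Gamma\backslash G$, with values in $[0,1]$ and $i$-th derivatives $O(\rho^{-i})$, such that:

- $\phi=1$ on $\mathcal CU_\rho$, and $\phi$ is supported in $\mathcal CU_{2\rho}$;
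- $\psi=1$ on $\Gamma gU_{K_0\rho}$, and $\psi$ is supported in $\Gamma gU_{2K_0\rho}$.

Put $I(Y)=\int_G\phi(h)\psi(ha(1/Y))\,dh$. In the coordinates $h=n(x)a(y)\bar n(u)$ we have $dh=y^{-2}dx\,dy\,du$ and
$$ha(1/Y)=n(x)a(y/Y)\bar n(u/Y).$$
For each $j$ counted in (b), the integrand of $I(Q)$ equals $1$ whenever $Q|x-x_j|$, $|y-\varphi(x)|$ and $|u|$ are at most a small multiple of $\rho$. So the count is $\ll Q\rho^{-3}I(Q)$. We must show that $I(Q)\ll\rho^5$.

We first prove this on average. Suppose $Y\in[Q,2Q]$ and the integrand is nonzero. Then some $n(x')a(y')\bar n(\theta')\in\Gamma g$ satisfies
$$\theta'\ll\rho,\qquad x=x'+O(\rho/Q),\qquad y/Y=y'(1+O(\rho)).$$
In particular $x'\ll1$ and $y'\asymp1/Q$. By (3), there are $O(\rho Q)$ such elements. For each one, the variables $x,y,u,\log Y$ are successively confined to intervals of lengths $O(\rho/Q)$, $O(\rho)$, $O(\rho)$, $O(\rho)$. Thus
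$$\int_Q^{2Q}I(Y)\frac{dY}Y\ll\rho^5.\tag{4}$$

After periodizing $\phi$, the function $I(Y)$ is a matrix coefficient of $L^2(\Gamma\backslash G)$. Both vectors have second Sobolev norm $O(\rho^{-2})$. The space $L^2(\Gamma\backslash G)$ is the sum of a tempered representation and finitely many irreducible ones, with Laplace eigenvalues $s_i(1-s_i)$ and $\frac12<s_i\le1$. The tempered part contributes $O(Y^{-1/3}\rho^{-4})$ for $Y\geq1$, by [CHH].

For the other parts we use Ratner's differential equation [Ra]. Let $b(u)$ be one of their contributions at $Y=e^u$. Let $\mathsf H,\mathsf E,\mathsf F$ generate $a(e^u),n(u),\bar n(u)$. The Casimir operator is $\mathsf H^2-\mathsf H+\mathsf{EF}$, and moving $\mathsf F$ past $a(e^{-u})$ produces a factor $e^{-u}$. Hence
$$b''+b'+s_i(1-s_i)b=O(e^{-u}\rho^{-4}),\qquad b(0),b'(0)\ll\rho^{-4}.$$
The characteristic roots are $s_i-1$ and $-s_i$. Variation of constants now gives
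$$I(Y)=\sum_i\alpha_iY^{s_i-1}+O(Y^{-1/3}\rho^{-4}),$$
with $\alpha_i$ independent of $Y$.

On the fixed finite-dimensional space spanned by the functions $y^{s_i-1}$ on $[1,2]$, the sup norm is bounded by a constant times the $L^1$ norm. Since $I\ge0$, (4) yields $I(Q)\ll\rho^5+Q^{-1/3}\rho^{-4}\ll\rho^5$. ∎

### 4.3. The basic inequality

Write $U\lessapprox U'$ for $U\ll_\varepsilon T^\varepsilon U'+T^{-50}$. For smooth periodic $E$, put $\tau[E]=\int_{\mathbb R/\mathbb Z}\tau E$. Unmarked norms are $L^2$ norms. Call two indices of a class *far* if $|\theta_j-\theta_{j'}|>(\log T)^2/Q$.

**Lemma 8.** *Let $1\le M\ll T$, and suppose that $\|E^{(i)}\|_\infty\ll_iT^2M^i$ for all $i\geq0$. Then*
$$M^{-k}|\tau[E]|^2\lessapprox\|E\|^2.\tag{5}$$
*Let $2\le Q\le M/4$. There are smooth functions $B_j$, supported in $[\frac12,3]$ and with $B_j^{(i)}\ll_i1$, such that the following holds with $F_j(v)=B_j(v)E(g_jv)$. For some class $\mathcal J$,*
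$$M^{-k}|\tau[E]|^2\lessapprox\frac1{Q^2}\Big\|\sum_{j\in\mathcal J}F_j\Big\|^2\lessapprox\frac{\|E\|^2}Q+\frac{|\mathcal O|}{Q^2},\qquad\mathcal O=\sum_{j,j'\in\mathcal J\ \mathrm{far}}\langle F_j,F_{j'}\rangle.\tag{6}$$

*Proof.* Let $N\ge4$, let $F$ be smooth and supported in $[\frac12,3]$, and let $g$ have no pole in $(0,4)$. Cut $F$ smoothly into pieces of width $1/N$. For a piece centred at $v_0$, use
$$\int(\tau|g)(v)\,\phi(N(v-v_0))\,dv=N^{\kappa/2-1}\int\big(\tau|gn(v_0)a(1/N)\big)\phi.$$
Apply (D2) and the one-dimensional Sobolev inequality to each piece, and sum. This gives
$$\int(\tau|g)F\ll N^{k/2}\sum_{i\le A_0+1}N^{-i}\|F^{(i)}\|.$$
If $\|F^{(i)}\|\ll_iT^3N^i$ for all $i$, then Plancherel's formula, split at frequency $NT^\varepsilon$, gives
$$N^{-k}\Big|\int(\tau|g)F\Big|^2\lessapprox\|F\|^2.\tag{7}$$

Fix a smooth $\chi$ supported in $[\frac34,\frac94]$ with $\sum_{j\in\mathbb Z}\chi(x-j)=1$. Taking $g=1$, $F=\chi E$ and $N=4M$ in (7) proves (5).

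Next, substitute $x=g_jv$ in the $j$-th term of $\tau[E]=\sum_{0\le j<Q}\int_{\mathbb R}\tau(x)E(x)\chi(Qx-j)\,dx$. We obtain
$$\tau[E]=Q^{\kappa/2-1}\sum_j\int(\tau|g_j)F_j,\qquad B_j(v)=(Qg_j'(v))^{1-\kappa/2}\chi(Qg_jv-j).$$
By (D1), the distributions $\tau|g_j$ in one class agree on $(0,4)$ up to unimodular constants. Absorb these constants into the $B_j$. Applying (7) to each class, with $N=M/Q$, gives the first inequality of (6).

By Lemma 7(a), each $j$ fails to be far from only $O(\log^2T)$ indices of its class. Also $\sum_j\|F_j\|^2\ll Q\|E\|^2$. The Cauchy–Schwarz inequality gives the second inequality. ∎

**Lemma 9.** *For $0<\eta<1$ there is $c>0$ with the following property. Let $T^{1/2}\le N\le T$ and $Q\ge N^{30\eta}$. For $j$ in a class $\mathcal J$, let $u_j$ be zero or a wave with parameter $(\theta_j,\sigma_j,\epsilon\sigma_j)$. Here $\sigma_j=r_j/\varphi(x_j)$, the function $\varphi$ is tame, and $0\le\epsilon\ll1/Q$. Let $u_j'$ be a second such family, with its own $\varphi$ and $\epsilon$. Then*
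$$\sum_{j,j'\ \mathrm{far}}\langle u_j,u'_{j'}\rangle\ll Q^2N^{-1/2-c}.$$

*Proof.* Far pairs are transversal. Let $H$ be a small power of $N$, and cut the $\theta$-range into intervals of length $1/H$. By Lemmas 5 and 7(a), far pairs from equal or adjacent intervals contribute
$$\ll Q\sum_{1\le i\ll Q/H}(Ni/Q)^{-1/2}\ll Q^2(NH)^{-1/2}.$$

All other pairs are far. Apply Proposition 6(i) to each of the remaining $O(H^2)$ pairs of intervals. If $|\sigma_j-\sigma|\le\rho=N^{-\eta}$, then $|r_j-\sigma\varphi(x_j)|\ll\rho$. So Lemma 7(b) allows $Z\ll Q$. These pairs contribute $O(H^{C+2}Q^2N^{-1/2-c})$, with the constants of Proposition 6. The lemma follows on choosing the exponent of $H$ small enough. ∎

## 5. Proof of Theorem 1

By reflection it suffices to bound $\lambda(-n)$ for large $n>0$. Take $E(x)=e(nx)$, $T=M=n$, an integer $Q\in[n^{1/3},n^{1/2}]$, and $N=n/Q$. Then
$$F_j(v)=e(nx_j)B_j(v)\,e\Big(\frac{Nr_jv}{1+\theta_jv}\Big)$$
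is a wave with parameter $(\theta_j,r_j,0)$. Lemmas 8 and 9, with $\eta=1/100$, give
$$n^{-1}|\lambda(-n)|^2\lessapprox Q^{-1}+N^{-1/2-c}.$$
The constant $c$ is absolute, and we may assume $c\le1/6$. With $Q=\lceil n^{1/3+c/2}\rceil$, the right side is $O(n^{-1/3-c/3})$. Hence $\lambda(-n)\ll n^{1/3-c/6+\varepsilon}$. ∎

## 6. Proof of Theorem 2

Fix $w\in C_c^\infty(\frac12,2)$. Let $1\ll X\le T$ and $M=T/X$. Put
$$e_t(x)=X^{-1/2}\sum_{m\in\mathbb Z}(x+m)^{it}w\Big(\frac{x+m}X\Big),\qquad P(t)=M^{(1-k)/2}\tau[e_t].$$

**Proposition 10.** *There is an absolute $\delta>0$ with the following property. If $W\subset[T,2T]$ is $1$-separated and $|P(t)|\ge V\ge1$ on $W$, then*
$$|W|\ll T^\varepsilon\min\big(TV^{-2},\,T^{2-4\delta}V^{-6}\big).$$

We prove this in §§6.1–6.4. Put $R=|W|$. Choose unimodular $\alpha_t$ with $\alpha_tP(t)=|P(t)|$, and let $E=\sum_{t\in W}\alpha_te_t$. Then $E$ satisfies the hypothesis of Lemma 8, and
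$$R^2V^2\le M^{1-k}|\tau[E]|^2.\tag{8}$$

### 6.1. The classical bounds

The mean value inequality for separated frequencies gives
$$\int_{X/2}^{2X}\Big|\sum_t\alpha_tx^{it}\Big|^2dx\ll XR.\tag{9}$$
So $\|E\|^2\ll XR$, by Cauchy–Schwarz in $m$. With (5) and (8), this proves $R\ll T^{1+\varepsilon}V^{-2}$.

Unfolding gives
$$\langle e_t,e_{t'}\rangle=X^{i(t-t')}\sum_{h\in\mathbb Z}\int u^{it}(u+h/X)^{-it'}w(u)\overline{w(u+h/X)}\,du.$$
The phase has derivative $\big((t-t')u+th/X\big)/\big(u(u+h/X)\big)$. Put $s=|t-t'|$. The term $h=0$ is $O((1+s)^{-2})$. A term with $|h|M$ exceeding a large multiple of $s$ is $O((|h|M)^{-2})$. Each of the remaining $O(s/M)$ terms is $O(s^{-1/2})$, since the numerator is linear with slope $\pm s$.

Thus, if $W$ lies in an interval of length $T_0\ge1$,
$$\|E\|^2\ll R+R^2T_0^{1/2}/M.\tag{10}$$
Following Huxley, subdivide $W$ into intervals of length $T_0=V^4T^{-4\varepsilon}$ and apply (5), (8) and (10) to each. For $V\ge T^{1/5}$ this gives, after renaming $\varepsilon$,
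$$R\ll T^\varepsilon MV^{-2}(1+TV^{-4}).\tag{11}$$

### 6.2. Large values do not cluster

Let $\log T\le Q\le M/4$ and $N=M/Q$. The functions of Lemma 8 are
$$F_j=X^{-1/2}\sum_m\sum_{t\in W}u_{j,m,t},\qquad u_{j,m,t}(v)=\alpha_tB_j(v)\,w\Big(\frac{g_jv+m}X\Big)(g_jv+m)^{it}.$$
Only $O(X)$ values of $m$ occur, and nonzero terms have $(x_j+m)/X\in[\frac13,3]$. Put
$$\omega=\frac{r_j}{Q(x_j+m)},\qquad\sigma=\frac{t\omega}{2\pi N}=\frac t{2\pi T}\cdot\frac{Xr_j}{x_j+m}\in[\tfrac1{20},2].\tag{12}$$
Then $g_jv+m=(x_j+m)\frac{1+(\theta_j+\omega)v}{1+\theta_jv}$, and so
$$(g_jv+m)^{it}=(x_j+m)^{it}e(N\psi_p(v)),\qquad p=(\theta_j,\sigma,\omega).$$

Thus each nonzero $u_{j,m,t}$ is a wave. For fixed $m$ and $t$, these waves have the form required in Lemma 9. Indeed, take $\epsilon=2\pi N/t$ and $\varphi(x)=\frac{2\pi T}t\cdot\frac{x+m}X$, with the last fraction truncated to $[\frac13,3]$.

**Lemma 11.** *If $X\le T^{1/10}$ and $T^{-1/300}\le\rho\le1$, then any interval of length $\rho T$ contains $O(\rho T^{1+\varepsilon}V^{-2})$ points of $W$.*

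*Proof.* We may assume that $W$ lies in the interval. Fix $t_0\in W$. Take $Q=\lceil T^{1/10}\rceil$, so that $N\gg T^{4/5}$. Put $F_{j,m}=\sum_tu_{j,m,t}$, and fix $m$.

Choose a smooth partition $\sum_i\chi_i^2=1$ of $[\frac12,3]$ by bumps of width $\rho$ centred at points $v_i$. On the support of $\chi_i$, every wave in $F_{j,m}$ has
$$\psi_p'=\xi_j+O(\rho),\qquad\xi_j=\sigma_j(1+\theta_jv_i)^{-2},$$
where $\sigma_j$ is the value (12) at $t_0$. Hence $\langle\chi_iF_{j,m},\chi_iF_{j',m}\rangle$ is negligible unless $\xi_j-\xi_{j'}\ll\rho$. Otherwise each integration by parts saves a factor $N\rho^2\gg T^{1/2}$.

For given $j$, this condition confines $(\theta_{j'},\sigma_{j'})$ to $O(1/\rho)$ squares of side $\rho$. By Lemma 7(b), it leaves $O(\rho Q)$ indices $j'$ in the class. Therefore, using Cauchy–Schwarz in $m$ and then (9),
$$\Big\|\sum_{j\in\mathcal J}F_j\Big\|^2\ll\sum_m\Big\|\sum_{j\in\mathcal J}F_{j,m}\Big\|^2\lessapprox\rho Q\sum_{j,m}\|F_{j,m}\|^2\ll\rho Q^2XR.$$
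Now (6) and (8) give $R^2V^2\ll T^\varepsilon M\rho XR=\rho T^{1+\varepsilon}R$. ∎

### 6.3. Cancellation among far pairs

Taking absolute values gives $\mathcal O\ll Q^2XR^2N^{-1/2}$, which would recover Jutila's bound. We save a fixed power over this.

**Lemma 12.** *There is an absolute $\delta_0>0$ such that, if $Q\ge\log T$, $N=M/Q\ge T^{3/5}$ and $R\ge N/V^2$, then*
$$\mathcal O\ll Q^2XR^2N^{-1/2}T^{-\delta_0}.$$

*Proof.* We have
$$\mathcal O=\frac1X\sum_{j,j'\ \mathrm{far}}\ \sum_{m,m'}\ \sum_{t,t'}\langle u_{j,m,t},u_{j',m',t'}\rangle.$$
We choose absolute constants $0<\eta_2\le\eta_1\le\frac1{10}$ below, first $\eta_1$ and then $\eta_2$.

*Case 1: $X,Q\le T^{\eta_1}$. We sum over $t,t'$.* Fix $j,j',m,m'$. Apply Proposition 6(ii) with $\eta=1/300$ and $H=4(X+1)Q$. By (12), $\sigma$ is linear in $t$ with slope $\asymp1/T$. Since $T=XQN$, Lemma 11 allows
$$Z\ll T^{1+\varepsilon}V^{-2}\le T^\varepsilon XQR.$$
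The sum over $t,t'$ is therefore $O(T^{2\varepsilon}(XQ)^{C+2}R^2N^{-1/2-c})$, with absolute $c$ and $C$. This saves a fixed power once $\eta_1$ is small.

*Case 2: $X>T^{\eta_1}$ and $Q\le T^{\eta_2}$. We sum over $m$.* Fix the other variables and insert (2), noting that $\Delta\ge1/Q$. Cut the range of $m$ into $O(Q)$ intervals whose length is a small multiple of $X/Q$.

Consider an interval on which the main term is not identically zero. By Lemma 5 and (12), the functions $v_*$, $\Phi$ and $\psi''(v_*)/\Delta$ of $m$ are holomorphic and bounded within distance $\gg X/Q$ of it. The amplitude thus has size and total variation $O((Q/N)^{1/2})$. The phase is
$$\phi(m)=\frac t{2\pi}\log(x_j+m)+N\Phi.$$

Choose the integer $l$ with $X^{-3/2}<TX^{-l}\le X^{-1/2}$. Since $T^{\eta_1}<X\le T^{2/5}$, we have $3\le l\le\eta_1^{-1}+2$. The $l$-th derivative of $N\Phi$ is $O(NQ^lX^{-l})$. If $\eta_2\le\eta_1^2/2$, then $NQ^l\le TQ^l/X=o(T)$. Hence $|\phi^{(l)}|\asymp\Lambda:=TX^{-l}$.

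Van der Corput's $l$-th derivative test [Ti, Theorem 5.13] bounds $\sum e(\phi(m))$ over any subinterval by a constant times
$$X\Lambda^{1/(2^l-2)}+X^{1-2^{2-l}}\Lambda^{-1/(2^l-2)}\ll X^{1-2^{-l-1}}.$$
By partial summation, the full sum over $m$ is
$$\ll Q^{3/2}N^{-1/2}X^{1-2^{-l-1}}+X(Q/N)^{3/2}.$$
This saves a fixed power over $XN^{-1/2}$ once $\eta_2$ is small in terms of $\eta_1$.

*Case 3: $Q>T^{\eta_2}$. We sum over $j,j'$.* For each of the $O(X^2R^2)$ choices of $m,m',t,t'$, apply Lemma 9 with $\eta=\eta_2/30$.

These three cases cover all possibilities. ∎

### 6.4. Proof of Proposition 10

Put $\delta=\min(\delta_0/20,1/400)$. For $V\le T^{1/4-\delta}$, the bound $R\ll T^{1+\varepsilon}V^{-2}$ suffices.

Suppose that $T^{1/4-\delta}<V\le T^{1/3}$, and put $N_0=T^{2-20\delta}V^{-4}$. If $M\le N_0T^{10\delta}$, then (11) gives $R\ll T^{2-6\delta+\varepsilon}V^{-6}$.

Otherwise take $Q=\lceil M/N_0\rceil>T^{10\delta}$. Then $N\asymp N_0$ and $N\ge T^{3/5}$. If $R<N/V^2$, we are done. If not, (6), (8), (10) and Lemma 12 give
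$$R^2V^2\ll T^\varepsilon\Big(NR+\frac{R^2T^{1/2}}Q+\frac{R^2T^{1-\delta_0}}{N^{1/2}}\Big)\ll T^\varepsilon\big(NR+R^2V^2T^{-8\delta}\big).$$
The last term is absorbed by the left side. Hence $R\ll T^\varepsilon N/V^2\ll T^{2-20\delta+\varepsilon}V^{-6}$.

At $V=T^{1/3}$ these bounds force $R=0$ for large $T$. So $R=0$ for every larger $V$ as well. ∎

### 6.5. Passage to the $L$-function

Choose $w_0\in C_c^\infty(\frac12,2)$ with $\sum_{X\in2^{\mathbb Z}}w_0(x/X)=1$ for $x>0$. Put
$$\mathcal M_\pm(z)=\sum_{X\in2^{\mathbb Z}}\int_0^\infty\tau(\pm x)x^{z-1}w_0(x/X)\,dx.$$
The terms decay rapidly as $X\to\infty$, because $\tau$ is periodic with mean zero.

Let $\tilde\tau$ be the distribution of $f|S$. The substitution $x\mapsto1/(qx)$ turns a term with $X<1$ into a term of the same shape, with data $\tilde\tau(\mp x)$, $\kappa-z$, $1/(qX)$ and $w_0(1/x)$. It introduces the factor $q^{\kappa/2-z}$ and a unimodular constant. Hence $\mathcal M_\pm$ is entire.

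For large $\Re z$, termwise integration shows that the frequency $n$ contributes $\Gamma(z)(2\pi|n|)^{-z}e^{\pm\operatorname{sgn}(n)\pi iz/2}$ times its Fourier coefficient to $\mathcal M_\pm$. Eliminating the negative frequencies and using the reflection formula for the gamma function gives
$$L\Big(z-\frac{\kappa-1}2,f\Big)=\frac{\Gamma(1-z)}{i(2\pi)^{1-z}}\Big(e^{\pi iz/2}\mathcal M_+(z)-e^{-\pi iz/2}\mathcal M_-(z)\Big).$$
Continue analytically to $z=\kappa/2+it$ with $T\le t\le2T$. By Stirling's formula,
$$L(\tfrac12+it,f)\ll T^{(1-k)/2}\big(|\mathcal M_+(z)|+|\mathcal M_-(z)|\big).$$

After the substitution above, every term has $X\gg1$. Those with $X>T$ are negligible in total, by integration by parts, since the phase $2\pi nx\pm t\log x$ has derivative of modulus at least $2\pi|n|-4$.

Each remaining term has modulus $T^{(k-1)/2}|P(t)|$ for a function $P$ as in Proposition 10. Here the factor $(x/X)^{\kappa/2-1}$ is absorbed into $w$, and the distribution is $\tau$ or $\tilde\tau$, possibly reflected or conjugated. Therefore
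$$|L(\tfrac12+it,f)|\ll1+\sum|P(t)|,$$
where the sum is over $O(\log T)$ such functions.

The measure of $\{t\in[T,2T]:|P(t)|\ge V\}$ is at most twice the size of a maximal $1$-separated subset. Summing Proposition 10 over dyadic $V\le T^{1/3}$ gives
$$\int_T^{2T}|L(\tfrac12+it,f)|^2dt\ll T^{1+\varepsilon},\qquad\int_T^{2T}|L(\tfrac12+it,f)|^6dt\ll T^{2-4\delta+\varepsilon}.$$
Summation over dyadic $T$ and Hölder's inequality complete the proof of Theorem 2. ∎
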